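\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\gt}{g_4^{\mathrm{top}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Bl}{Bl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{Brunnian twists and the complexity of slicing knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the computational complexity of slicing a knot, using twists that preserve a Seifert surface and its Seifert matrix. We prove that it is NP-hard to decide whether a knot is slice, smoothly or topologically. In fact it is NP-hard to distinguish ribbon knots from knots of four-genus at least $c^{1-\epsilon}$, where $c$ is the number of crossings in the given diagram. We also prove that the Gordian distance between two knots is NP-hard to approximate within any constant factor. As an application we show that it is NP-hard to decide whether a closed $3$-manifold embeds in $S^4$.
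\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

One of the basic problems of knot theory is to decide from a diagram whether a knot is slice. A knot $K\subset S^3$ is smoothly (respectively topologically) \emph{slice} if it bounds a smooth (respectively locally flat) disc in $B^4$. More generally, $\gt(K)$ denotes the least genus of a locally flat oriented surface in $B^4$ with boundary $K$. The knot is \emph{doubly slice} if it is the equatorial cross-section of an unknotted $2$-sphere in $S^4$. No algorithm for recognizing slice knots is known, and it is natural to ask whether the problem is provably hard.

For links there are results of this kind. De Mesmay, Rieck, Sedgwick and Tancer \cite{MRST} proved that computing the four-ball Euler characteristic of a link is NP-hard. The same is true of the unlinking number, by their work and that of Koenig and Tsvietkova \cite{KT}. These reductions use links with an unbounded number of components, and to our knowledge the complexity of sliceness and of the four-genus has remained open for knots. The passage to knots in $S^3$ is not a formality. For example, bounding the Seifert genus from above is NP-complete for knots in arbitrary $3$-manifolds \cite{AHT}, but for knots in $S^3$ it lies in both NP and co-NP \cite{AHT,Lackenby}.

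In this paper we show that the four-dimensional problems are hard already for knots. A hypergraph is \emph{$r$-uniform} if each edge has exactly $r$ vertices. It is \emph{$2$-colourable} if its vertices can be coloured red and blue so that every edge contains both colours. For $3$-uniform hypergraphs, $2$-colourability is NP-complete \cite{Lovasz}.

\begin{theorem}\label{main}
There is a polynomial time algorithm that assigns to each $3$-uniform hypergraph $G$ a diagram of a knot $K_G$ with the following properties.
\begin{enumerate}
\item If $G$ is $2$-colourable, then $K_G$ is ribbon and smoothly doubly slice.
\item If $G$ is not $2$-colourable, then $\gt(\#^N K_G)\geq N/4$ for every $N\geq 1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{hard}
(a) It is NP-hard to decide whether a knot, given by a diagram, is ribbon. In both the smooth and the topological category, it is NP-hard to decide whether it is slice, whether it is doubly slice, and whether it has finite order in the concordance group.

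(b) For every $\epsilon>0$, it is NP-hard to distinguish $c$-crossing diagrams of ribbon knots from $c$-crossing diagrams of knots with $\gt\geq c^{1-\epsilon}$.
\end{corollary}

Since the four-genus is at most $c/2$, the exponent in (b) is optimal. Theorem \ref{main} also has a consequence for $3$-manifolds. Matou\v{s}ek, Tancer and Wagner \cite{MTW} showed that embeddability of simplicial complexes in $\mathbb{R}^4$ is NP-hard, but their complexes are not manifolds.

\begin{corollary}\label{embed}
It is NP-hard to decide whether a closed orientable $3$-manifold, given by a surgery diagram, embeds smoothly in $S^4$. The same holds for locally flat embeddings.
\end{corollary}

The \emph{Gordian distance} $d(K,K')$ is the least number of crossing changes needed to turn $K$ into $K'$. Our construction applies to it as well.

\begin{theorem}\label{gordian}
For every constant $\alpha\geq 1$, it is NP-hard to approximate $d(K,K')$ within a factor of $\alpha$. This holds even when $K'$ is a connected sum of trefoils and $K$ and $K'$ have a common Seifert matrix.
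\end{theorem}

Our twists are similar in form to those in the work of Balm, Friedl, Kalfagianni and Powell on cosmetic crossings \cite{BFKP}. They place the crossing circle in the complement of a Seifert surface. The surface then survives the twist, its Seifert matrix changes in one diagonal entry, and curves that miss the crossing arc are unaffected. A change that the Alexander polynomial misses forces a curve of self-linking zero, and may still be detected in a covering space. We choose twisting circles in the complement of a surface so that the Seifert matrix does not change at all. Each circle is Brunnian with respect to a few bands of the surface, so it has no effect on a system of curves that misses one of those bands. Each twist contributes a single diagonal entry in a metabelian cover, where a signature detects it. Since we choose the circles ourselves, we do not need the theorem of Gabai that is used in \cite{BFKP} to move them off the surface.

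The other ingredients have the following sources. Borromean rings serve as clauses in \cite{MRST}. Surgery curves with prescribed equivariant self-linking go back to Levine \cite{Levine}. Metabelian signature obstructions are due to Casson and Gordon \cite{CG} and, in the form used here, to Cochran, Orr and Teichner \cite{COT}. They were turned into genus bounds in \cite{Gilmer,Cha08,CMP}. The device of obstructing both ribbon discs of the knot $9_{46}$ by modifying its two bands is familiar from the work of Cochran, Harvey and Leidy \cite{CHL}. The new point is a twist that disappears when any one of several bands is removed, and whose signature defect is never negative. The second property prevents different twists from cancelling, whatever surface the knot bounds in $B^4$.

\smallskip

Here is the plan of the paper. In Section \ref{sec:twists} we construct the twists. Sections \ref{sec:module} and \ref{sec:signatures} contain two obstructions. The first says that few bands die in the Alexander module of a small $4$-manifold (Theorem \ref{lost}). The second says that almost every twist involves a band that dies (Theorem \ref{alive}). We combine them to prove Theorem \ref{main} in Section \ref{sec:slice} and Theorem \ref{gordian} in Section \ref{sec:gordian}. The corollaries are proved in Section \ref{sec:more}.

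All knots and manifolds are oriented. We write $M_K$ for the result of $0$-surgery on $K$, and $\Lambda=\QQ[t,t^{-1}]$.

\section{Twists and bands on surfaces}\label{sec:twists}

In this section we construct a Brunnian curve in a handlebody and use it to modify Seifert surfaces (Proposition \ref{prop:twist}).

Fix $r\geq 1$. Let $D$ be a disc, let $D_1,\dots,D_r$ be disjoint discs in its interior, and put
\[ D^\circ=D\smallsetminus\textstyle\bigcup_i \operatorname{int}D_i,\qquad H=D^\circ\times[0,1]. \]
The group $\pi_1(H)$ is free on loops $x_1,\dots,x_r$ around the holes. We write $t_i$ for the image of $x_i$ in $H_1(H)$.

Let $\gamma\subset H$ be a null-homotopic knot. Attach a $2$-handle to $H\times[0,1]$ along $\gamma\times\{1\}$ with framing $+1$, measured in the ball $D\times[0,1]$. The core of the handle and a null-homotopy of $\gamma$ form an immersed sphere $S$. Let $\lambda(\gamma)\in\ZZ[t_1^{\pm1},\dots,t_r^{\pm1}]$ be the image of the equivariant intersection number of $S$ with itself. If the double points $p$ of $S$ have signs $\epsilon_p$ and double point loops $g_p\in H_1(H)$, then
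\begin{equation}\label{eq:wall}
\lambda(\gamma)=1+\sum_p\epsilon_p\,(g_p+g_p^{-1}-2).
\end{equation}
The constant term is determined by the fact that setting every $t_i=1$ gives the framing.

\begin{lemma}\label{brunnian}
There is a null-homotopic knot $\gamma\subset H$ such that
\begin{enumerate}
\item for each $i$, $\gamma$ bounds an embedded disc in $H\cup(D_i\times[0,1])$;
\item $\lambda(\gamma)=1-2r^{2r}\prod_{i=1}^r(2-t_i-t_i^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose two nearby points $a,b$ in the interior of $D^\circ$. The group $\pi_1(D^\circ\smallsetminus b,a)$ is free on $x_1,\dots,x_r$ and a small loop $y$ around $b$. An element $w$ of this group defines a two-strand braid in $H$, in which the strand at $b$ is vertical and the strand at $a$ traces out $w$. Join the two strands by a short cap at the top and a short cup at the bottom, and call the resulting knot $\gamma_w$. For $w=1$ this knot bounds a disc in $H$.

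Suppose that $w$ lies in the normal closure $N$ of $y$, and write $w=\prod_k g_ky^{\epsilon_k}g_k^{-1}$, where the $g_k$ are words in the $x_i$. Each factor is removed by passing one strand through the other once. Hence $\gamma_w$ is null-homotopic. The $k$th double point of this null-homotopy has loop $g_k^{\pm1}$ and sign $\sigma\epsilon_k$, where $\sigma=\pm1$ depends only on orientation conventions. Put
\[ \delta(w)=\sum_k\epsilon_k[g_k]\in\ZZ[t_1^{\pm1},\dots,t_r^{\pm1}]. \]
This is the abelianized Fox derivative $\partial w/\partial y$ at $y=1$. It is a homomorphism on $N$, and $\delta(x_iwx_i^{-1})=t_i\delta(w)$. In particular $\delta([x_i^{\pm1},w])=(t_i^{\pm1}-1)\delta(w)$.

Now define $w_0=y$ and $w_i=[x_i^{-1},[x_i,w_{i-1}]]$ for $1\leq i\leq r$. Then
\[ \delta(w_r)=\prod_{i=1}^r(2-t_i-t_i^{-1}). \]
This polynomial is symmetric and vanishes when all $t_i=1$. So by \eqref{eq:wall}, the word $w=w_r^{\,m}$ gives $\lambda(\gamma_w)=1+2\sigma m\,\delta(w_r)$. Taking $m=-\sigma r^{2r}$ gives (2). If the $i$th hole is filled in, then $x_i$ becomes trivial, and hence so does $w$. The braid is then isotopic to the trivial braid, which gives (1).
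\end{proof}

We will apply the lemma to surfaces assembled from two kinds of genus one surface. We regard each as a disc with two bands. The meridians of the bands form the basis of the first homology of the complement that is dual, under linking, to the cores of the bands.

\begin{define}\label{blocks}
A \emph{pretzel block} is the standard genus one Seifert surface of $9_{46}=P(3,3,-3)$. It contains two curves meeting once, each of which runs through the negative twist region and one of the positive ones. Both are unknotted and have self-linking zero. We take them as the cores of the bands, so that the Seifert matrix is
\[ \begin{pmatrix}0&2\\1&0\end{pmatrix}. \]
Both bands are \emph{marked}. We call one red and the other blue.

A \emph{trefoil block} is the plumbing of two Hopf bands of the same sign, with Seifert matrix
\[ \pm\begin{pmatrix}1&1\\0&1\end{pmatrix}. \]
Only one band is marked. The Hopf annulus formed by the other band lies in a small ball $Z$. If the full twist is removed from that band, its core bounds a disc in $Z$ whose interior misses the surface.
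\end{define}

Let $F$ be a boundary connected sum of $s$ blocks lying in disjoint balls. We always assume that these are all pretzel blocks or all trefoil blocks; the latter may have either sign. Let $\LL$ be a finite list, with repetitions allowed, of $r$-element sets of marked bands.

For each entry $h$ of $\LL$ choose a ball $B_h\cong D\times[0,1]$ that meets $F$ in $r$ rectangles, one cut from each band in $h$. We require the $i$th rectangle to be the product of an arc in $\operatorname{int}D_i$ with $[0,1]$, with the band running vertically. The balls $B_h$ are to be disjoint from each other and from the balls $Z$. Let $\gamma_h\subset H_h\subset B_h$ be the copies of $\gamma\subset H$. The curves $\gamma_h$ form an unlink disjoint from $F$. So $+1$-surgery on all of them gives $S^3$ again, and $F$ becomes a Seifert surface for a new knot, which we denote by $K(F,\LL)$. The choice of balls will play no role beyond part (3) below.

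\begin{prop}\label{prop:twist}
The construction has the following properties.
\begin{enumerate}
\item The surgery does not change the Seifert matrix of $F$, and the meridians of the bands remain dual to their cores. After the surgery, the meridian $\mu_h$ of $\gamma_h$ is null-homologous in $S^3\smallsetminus F$.
\item Let $F_0\subset F$ be obtained by deleting some bands or some entire blocks. If every entry of $\LL$ contains a deleted band, then the surgery does not change the isotopy class of $F_0$.
\item For fixed $r$, the balls can be chosen so that a diagram of $K(F,\LL)$ is computable in time polynomial in $s$ and the length of $\LL$.
\end{enumerate}
\end{prop}

\begin{proof}
The surgery changes the linking number of two disjoint curves $a,a'$ by
\[ -\sum_h\lk(a,\gamma_h)\lk(a',\gamma_h). \]
This vanishes if $a$ lies on $F$, because $\gamma_h$ is null-homotopic in the complement of $F$. A class in $H_1(S^3\smallsetminus F)$ is determined by its linking numbers with the curves on $F$, so (1) follows.

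In the situation of (2), Lemma \ref{brunnian}(1) shows that each $\gamma_h$ bounds a disc in $B_h$ disjoint from $F_0$. Surgery on the boundaries of these disjoint discs has no effect on $F_0$.

For (3), draw the blocks in a row, and draw one box for each entry of $\LL$ in a second row. From each band in $h$ pull a thin finger over the diagram, so that its tip passes through the box of $h$. The fingers can be routed so that each crosses every block and every other finger a bounded number of times. The surgery replaces the contents of each box by one fixed tangle, which depends only on $r$.
\end{proof}

\section{Obstructions from the Alexander module}\label{sec:module}

In this section we show that a $4$-manifold with small second Betti number cannot kill the Alexander modules of many blocks.

A \emph{filling} of a knot $K$ is a compact connected topological $4$-manifold $W$ with $\partial W=M_K$ such that $H_1(M_K;\ZZ)\to H_1(W;\ZZ)$ is an isomorphism. For a filling we have $b_3(W)=b_1(W,M_K)=0$, so $\chi(W)=b_2(W)$. We begin with two standard lemmas; compare \cite{Cha08,CMP}.

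\begin{lemma}\label{filling}
If $\gt(K)=g$, then $K$ has a filling with $b_2=2g$.
\end{lemma}

\begin{proof}
Let $\Sigma\subset B^4$ be a locally flat surface of genus $g$ bounded by $K$. It has a normal bundle \cite[Section 9.3]{FQ}. Its exterior $E$ has $H_1(E)\cong\ZZ$ and $\chi(E)=2g$. Trivialize the normal bundle so that the parallel copy of $\Sigma$ induces the zero map $H_1(\Sigma)\to H_1(E)$. Let $U$ be a handlebody with $\partial U=\Sigma\cup D^2$, and put $W=E\cup_{\Sigma\times S^1}(U\times S^1)$. Then $\partial W=M_K$, the group $H_1(W)\cong\ZZ$ is generated by a meridian of $K$, and $\chi(W)=2g$.
\end{proof}

If $\Gamma$ is a poly-(torsion-free abelian) group, then $\QQ\Gamma$ has a skew field of fractions $\KK$ \cite[Proposition 2.5]{COT}.

\begin{lemma}\label{rank}
Let $W$ be a filling of $K$. Let $\pi_1(W)\to\Gamma$ be a homomorphism to a poly-(torsion-free abelian) group that is non-trivial on $\pi_1(M_K)$. Then $H_2(W;\KK)$ and $H_2(W,M_K;\KK)$ have dimension $b_2(W)$.
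\end{lemma}

\begin{proof}
For a connected finite complex with a non-trivial coefficient system of this kind, $H_0(\,\cdot\,;\KK)=0$ and $\dim H_1(\,\cdot\,;\KK)\leq b_1-1$ \cite[Propositions 2.9 and 2.11]{COT}. Thus $H_0(W;\KK)$, $H_1(W;\KK)$ and $H_0(M_K;\KK)$ vanish, and therefore so does $H_1(W,M_K;\KK)$. By duality $H_3(W;\KK)=H_4(W;\KK)=0$. Hence $\dim H_2(W;\KK)=\chi(W)=b_2(W)$, and the relative statement follows by duality.
\end{proof}

Now let $K=K(F,\LL)$, and let $V$ be the Seifert matrix of $F$. The rational Alexander module $A=H_1(M_K;\Lambda)$ is presented by $tV-V^T$, with the meridians of the bands as generators. In terms of these generators the Blanchfield form $\Bl$ is given by the inverse of this matrix, up to a factor $1-t$ and conventions; see \cite{FP}. By Proposition \ref{prop:twist}(1), $A$ is therefore an orthogonal direct sum of non-singular summands, one for each block.

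The summand of a pretzel block is $\Lambda/((t-2)(2t-1))$, and the meridians of its two bands generate it. The summand of a trefoil block is $\Lambda/(t^2-t+1)$. It is generated by the meridian of the marked band alone, because the off-diagonal entries of its presentation matrix are units.

\begin{define}\label{dead}
Let $W$ be a filling of $K$, and let $P$ be the kernel of $A\to H_1(W;\Lambda)$. A marked band is \emph{dead} if its meridian lies in $P$. A block is \emph{lost} if all its marked bands are dead. An entry of $\LL$ is \emph{alive} if none of its bands is dead.
\end{define}

\begin{theorem}\label{lost}
For any filling $W$ of $K(F,\LL)$, at most $b_2(W)$ blocks are lost.
\end{theorem}

\begin{proof}
Let $\partial\colon H_2(W,M_K;\Lambda)\to A$ be the boundary map. Its image is $P$. We first recall why
\begin{equation}\label{eq:perp}
\Bl(\partial z,y)=0\quad\text{whenever $z$ is torsion and $y\in P$};
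\end{equation}
compare the proof of \cite[Theorem 4.4]{COT}. Work in the infinite cyclic covers. Represent $z$ by a relative cycle $c$, and suppose that $fz=0$ with $0\neq f\in\Lambda$. Then there is a $2$-chain $e$ in the cover of $M_K$ such that $fc-e$ is a boundary in the cover of $W$. Let $y$ bound a $2$-chain $c'$ in the cover of $W$. The equivariant intersection number of $fc-e$ with $c'$ is zero, so $e\cdot y=\pm f\,(c\cdot c')$. Hence $\Bl(\partial z,y)=f^{-1}(e\cdot y)$ is zero in $\QQ(t)/\Lambda$.

Suppose that $k$ blocks are lost. Let $Q\subset P$ be the sum of their summands, and let $p\colon A\to Q$ be the orthogonal projection. The map $p\circ\partial$ is onto. Since $\Bl$ is non-singular on $Q$, equation \eqref{eq:perp} shows that $p\circ\partial$ vanishes on the torsion submodule. By Lemma \ref{rank} with $\Gamma=\ZZ$, the quotient of $H_2(W,M_K;\Lambda)$ by its torsion is free of rank $b_2(W)$. So $Q$ can be generated by $b_2(W)$ elements. But $Q$ is a direct sum of $k$ copies of one non-zero cyclic module, so it needs $k$ generators.
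\end{proof}

\section{Further obstructions: signatures of metabelian covers}\label{sec:signatures}

In this section we bound the number of entries that are alive. Our goal is the following.

\begin{theorem}\label{alive}
There is a universal positive integer $C$ with the following property. If $F$ has $s$ blocks and $W$ is a filling of $K(F,\LL)$, then at most $2b_2(W)+Cs$ entries of $\LL$, counted with repetition, are alive.
\end{theorem}

The proof uses the von Neumann invariant $\rho(M,\varphi)\in\mathbb{R}$ of a closed $3$-manifold $M$ with a homomorphism $\varphi\colon\pi_1(M)\to\Gamma$. It is additive under disjoint union and changes sign with the orientation. We need the following facts. For the first three, see \cite[Section 5]{COT}. The fourth is Cha's linear form of the Cheeger--Gromov bound \cite[Theorem 1.9]{Cha16}.

\begin{enumerate}
\item[(R1)] If $M=\partial X$ for a compact topological $4$-manifold $X$ over which $\varphi$ extends, then $\rho(M,\varphi)=\sign^{(2)}_\Gamma(X)-\sign(X)$.
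\item[(R2)] If $\Gamma$ is poly-(torsion-free abelian), then $|\sign^{(2)}_\Gamma(X)|\leq\dim H_2(X;\KK)$.
\item[(R3)] Let $\Pi\subset\Gamma$ be a finitely generated free abelian subgroup and let $\lambda\in\ZZ\Pi$ be hermitian. Then the $L^2$-signature over $\Gamma$ of the $1\times1$ matrix $(\lambda)$ is $\int\sign\chi(\lambda)\,d\chi$. The integral is over the torus of unitary characters of $\Pi$, with Haar measure of total mass one.
\item[(R4)] There is a universal integer $C_1$ such that, for every non-trivial knot $J$ of crossing number $c$ and every $\varphi$, we have $|\rho(M_J,\varphi)|\leq C_1c$.
\end{enumerate}

We also need an elementary estimate. It allows arbitrary relations among the elements $u_i$, which matters because we have no control over $W$.

\begin{lemma}\label{integral}
Let $u_1,\dots,u_r$ be elements of a finitely generated free abelian group $\Pi$, and put
\[ \lambda=1-2r^{2r}\prod_{i=1}^r(2-u_i-u_i^{-1}),\qquad \theta=1-\int\sign\chi(\lambda)\,d\chi. \]
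Then $\theta\geq0$. If no $u_i$ is the identity, then $\theta\geq1$.
\end{lemma}

\begin{proof}
The first claim is clear. If $u_i\neq1$, then $u_i$ has infinite order, so $\chi(u_i)$ is uniformly distributed on the unit circle. Since $|1-e^{i\vartheta}|\geq2|\vartheta|/\pi$ for $|\vartheta|\leq\pi$, the set on which $|1-\chi(u_i)|<1/r$ has measure at most $1/(2r)$. The complement of these $r$ sets has measure at least $1/2$, and on it
\[ \chi(\lambda)=1-2r^{2r}\prod_i|1-\chi(u_i)|^2\leq-1. \]
So the integral is at most $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alive}]
Write $K=K(F,\LL)$, and let $J$ be the boundary of $F$ before the surgery. Put $\pi=\pi_1(W)$. Its commutator subgroup $\pi'$ is the fundamental group of the infinite cyclic cover. Define
\[ \Gamma=\pi\big/\ker\bigl(\pi'\to H_1(W;\Lambda)\bigr). \]
This is an extension of $\ZZ$ by a torsion-free abelian group. Let $\varphi\colon\pi_1(M_K)\to\Gamma$ be the induced map. By (R1), (R2) and Lemma \ref{rank},
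\begin{equation}\label{eq:rhoK}
|\rho(M_K,\varphi)|\leq2b_2(W).
\end{equation}

Loops in $S^3\smallsetminus F$ lift to the infinite cyclic cover. So on such loops $\varphi$ takes values in a torsion-free abelian group, and it factors through $H_1(S^3\smallsetminus F)$. The meridian of a marked band has trivial image exactly when the band is dead. Moreover $\varphi(\mu_h)=1$ for every $h$, by Proposition \ref{prop:twist}(1).

Let $X$ be obtained from $M_J\times[0,1]$ by attaching a $+1$-framed $2$-handle along each $\gamma_h$. This is a cobordism from $M_J$ to $M_K$. Turned upside down, it is built on $M_K$ by attaching $2$-handles along the curves $\mu_h$. Hence $\varphi$ extends over $X$. Let $\varphi'$ be the restriction of the extension to $M_J$. The knot $J$ has crossing number at most $9s$, so with $C=9C_1$, fact (R4) gives
\begin{equation}\label{eq:rhoJ}
|\rho(M_J,\varphi')|\leq Cs.
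\end{equation}

Next we compute the signatures of $X$. Each $\gamma_h$ is null-homotopic in $H_h$. Therefore, with either $\ZZ$ or $\ZZ\Gamma$ coefficients, $H_2(X)$ is the direct sum of $H_2(M_J)$ and a free module on spheres $S_h$. Here $S_h$ lies in the union of $H_h\times[0,1]$ and the corresponding handle. The first summand is in the radical of the intersection form, and the spheres are pairwise disjoint. So the form is diagonal, with one entry for each $h$. Over $\ZZ$ every entry is $1$.

The group $\pi_1(H_h)$ is generated by loops on $\partial H_h$, and these are unaffected by the surgery. So its image in $\Gamma$ is a free abelian group $\Pi_h$, generated by the images $u_1,\dots,u_r$ of the meridians of the bands in $h$. Over $\ZZ\Gamma$, the entry for $h$ is obtained from $\lambda(\gamma)$ by substituting $u_i$ for $t_i$. By Lemma \ref{brunnian}(2), this is the element $\lambda$ of Lemma \ref{integral}. Let $\theta_h$ be the corresponding number $\theta$. Then (R1) and (R3) give
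\[ \sum_h\theta_h=\sign(X)-\sign^{(2)}_\Gamma(X)=\rho(M_J,\varphi')-\rho(M_K,\varphi). \]
By \eqref{eq:rhoK} and \eqref{eq:rhoJ}, the right-hand side is at most $2b_2(W)+Cs$. By Lemma \ref{integral}, every $\theta_h$ is non-negative, and $\theta_h\geq1$ when $h$ is alive.
\end{proof}

\section{Slice knots}\label{sec:slice}

In this section we combine the two obstructions to prove Theorem \ref{main}.

Let $G$ be a $3$-uniform hypergraph with $n$ vertices. Let $F$ consist of one pretzel block for each vertex. Each edge of $G$ determines two sets of three bands: the red bands of its vertices, and the blue bands of its vertices. Let $\LL$ list each of these sets $m$ times, where
\[ m=2(Cn+1). \]
We define $K_G=K(F,\LL)$. By Proposition \ref{prop:twist}(3), a diagram of $K_G$ can be computed in polynomial time.

\begin{prop}\label{yes}
If $G$ is $2$-colourable, then $K_G$ is ribbon and smoothly doubly slice.
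\end{prop}

\begin{proof}
Fix a $2$-colouring. Obtain $F_0$ from $F$ by deleting, in each block, the band whose colour is that of the vertex. Obtain $F_1$ by deleting the other bands instead. Every edge has vertices of both colours, so in both cases every entry of $\LL$ contains a deleted band. By Proposition \ref{prop:twist}(2), after the surgery each $F_i$ is still a boundary connected sum of $n$ unknotted, untwisted annuli lying in disjoint balls.

In particular $\partial F_0$ is an unlink of $n+1$ components. It is obtained from $K_G$ by $n$ band moves, so $K_G$ is ribbon.

For the second claim we use a standard construction. The cores of the annuli in $F_i$ form an unlink $L_i\subset F$, on which $F$ induces the zero framing. Write $S^4$ as the union of a collar $S^3\times[-1,1]$ and two $4$-balls. The links $L_0\times\{-1\}$ and $L_1\times\{1\}$ bound disjoint discs in these balls. Since the framings are zero, the discs can be thickened to $3$-dimensional $2$-handles attached to $F\times[-1,1]$. Call the resulting $3$-manifold $Y\subset S^4$.

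Now $F\times[-1,1]$ is a handlebody with one $1$-handle for each band. Each of the $2n$ attaching curves runs once over its own $1$-handle and over no other. So all the handles cancel, and $Y$ is a $3$-ball. Its boundary is an unknotted sphere that meets $S^3\times\{0\}$ in $K_G$.
\end{proof}

\begin{prop}\label{no}
If $G$ is not $2$-colourable, then every filling $W$ of $\#^NK_G$ has $b_2(W)\geq N/2$.
\end{prop}

\begin{proof}
The knot $\#^NK_G$ is obtained by our construction from $N$ copies of $F$, each with its own copy of $\LL$. There are $nN$ blocks in all. Suppose that $b_2(W)<N/2$. By Theorem \ref{lost}, more than $N/2$ copies of $F$ contain no lost block.

Consider such a copy. Each of its blocks has at most one dead band. Give each vertex the colour of the dead band in its block, or an arbitrary colour if there is none. Since $G$ is not $2$-colourable, some edge is monochromatic, say red. None of the three blue bands of this edge is dead. So at least $m$ entries belonging to this copy are alive.

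In total, more than $mN/2=N+CnN$ entries are alive. But by Theorem \ref{alive} their number is at most $2b_2(W)+CnN<N+CnN$, a contradiction.
\end{proof}

Theorem \ref{main} follows from Propositions \ref{yes} and \ref{no} and Lemma \ref{filling}.

\section{Crossing changes and Gordian distance}\label{sec:gordian}

In this section we prove Theorem \ref{gordian}. A \emph{vertex cover} of a hypergraph $G$ is a set of vertices that meets every edge. Let $\tau(G)$ be the least size of a vertex cover. We will use the following result of Dinur, Guruswami, Khot and Regev.

\begin{theorem}[\cite{DGKR}]\label{cover}
For every $r\geq3$ and $\epsilon>0$, it is NP-hard to approximate $\tau(G)$ within a factor of $r-1-\epsilon$ for $r$-uniform hypergraphs $G$.
\end{theorem}

Let $G$ be an $r$-uniform hypergraph with $n$ vertices. Let $F$ consist of one right-handed trefoil block for each vertex, so that its boundary is the connected sum $T_n$ of $n$ right-handed trefoils. Each edge determines a set of $r$ marked bands. Let $\LL$ list each of these sets $m=2(C+1)n$ times, and put $K=K(F,\LL)$.

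\begin{prop}\label{distance}
We have $\tfrac12\tau(G)\leq d(K,T_n)\leq2\tau(G)$.
\end{prop}

\begin{proof}
Let $S$ be a vertex cover of size $\tau(G)$. In each block belonging to $S$, remove the full twist from the unmarked band. This is a single crossing change, realized by twisting along an arc on $F$ as in \cite{BFKP}. It changes one diagonal entry of the Seifert matrix from $\pm1$ to $0$. The core of that band now bounds a disc in the ball $Z$, with interior disjoint from the surface.

Compressing along this disc replaces the block by a disc, attached to the rest of the surface along an arc and disjoint from all the curves $\gamma_h$. So, in the complement of these curves, the new knot is isotopic to the boundary of the surface $F_0$ obtained by deleting the blocks belonging to $S$. Every entry of $\LL$ contains a deleted band. By Proposition \ref{prop:twist}(2), the $\tau(G)$ crossing changes have turned $K$ into $T_{n-\tau(G)}$. A further $\tau(G)$ crossing changes give $T_n$. This proves the upper bound.

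For the lower bound, let $-T_n$ be the concordance inverse of $T_n$ and put $g=\gt(K\#{-T_n})$. A crossing change gives a cobordism of genus one, so $g\leq d(K,T_n)$. The knot $K\#{-T_n}$ is obtained by our construction from a surface with $2n$ trefoil blocks and the same list $\LL$. Let $W$ be a filling of it with $b_2(W)=2g$.

Suppose that $2g<\tau(G)$. By Theorem \ref{lost}, fewer than $\tau(G)$ marked bands are dead. So some edge of $G$ has no dead band, and at least $m$ entries are alive. On the other hand $\tau(G)\leq n$, so by Theorem \ref{alive} their number is at most
\[ 4g+2Cn<2n+2Cn=m. \]
This contradiction shows that $2g\geq\tau(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gordian}]
Fix $r>4\alpha+2$. Given an $r$-uniform hypergraph $G$, diagrams of $K$ and $T_n$ can be computed in polynomial time, and the two knots have a common Seifert matrix, by Proposition \ref{prop:twist}. Suppose that $d(K,T_n)\leq x\leq\alpha\,d(K,T_n)$. Then Proposition \ref{distance} gives
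\[ \tau(G)\leq2x\leq4\alpha\,\tau(G). \]
The result follows from Theorem \ref{cover}.
\end{proof}

\section{More applications}\label{sec:more}

In this section we deduce the two corollaries of Theorem \ref{main} and record what the method leaves open.

\subsection{Concordance and the four-genus}

\begin{proof}[Proof of Corollary \ref{hard}]
(a) If $G$ is $2$-colourable, then $K_G$ has all the listed properties. Otherwise no positive multiple of $K_G$ is topologically slice, so $K_G$ has none of them.

(b) We may assume that $\epsilon<1$. Let the diagram of $K_G$ have $c_0\geq1$ crossings, and put $N=(4c_0)^{\lceil1/\epsilon\rceil}$. For fixed $\epsilon$, a diagram of $\#^NK_G$ with $c=Nc_0$ crossings can be computed in polynomial time. If $G$ is $2$-colourable, this knot is ribbon. Otherwise, since $N^\epsilon\geq4c_0$, its topological four-genus is at least
\[ N/4\geq N^{1-\epsilon}c_0\geq c^{1-\epsilon}. \qedhere \]
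\end{proof}

\subsection{Embeddings in the four-sphere}

\begin{proof}[Proof of Corollary \ref{embed}]
Let $M=M_{K_G}$, and suppose first that $G$ is $2$-colourable. Then $K_G$ is the cross-section of a smoothly unknotted sphere, and it is well known that $M$ then embeds smoothly in $S^4$; compare \cite{GL}. Indeed, surgery on that sphere turns $S^4$ into $S^1\times S^3$ and turns the equator into $M$. A meridian of $K_G$, pushed off $M$, generates $\pi_1(S^1\times S^3)$. Surgery on this circle gives $S^4$.

Conversely, suppose that $M$ has a locally flat embedding in $S^4$, with complementary regions $W_1$ and $W_2$. The Mayer--Vietoris sequence gives
\[ \ZZ\cong H_1(M)\cong H_1(W_1)\oplus H_1(W_2). \]
After relabelling, $W_1$ is a filling of $K_G$ and $H_1(W_2)=0$. By Alexander duality $b_2(W_1)=b_1(W_2)=0$. Proposition \ref{no} with $N=1$ now shows that $G$ is $2$-colourable.
\end{proof}

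\begin{remark}
Theorem \ref{gordian} says nothing about the unknotting number. Its lower bound depends on most of the Alexander module surviving the crossing changes, and this fails when the target is the unknot. Also, all our obstructions are topological, so they do not address the following.
\end{remark}

\begin{question}
Is it NP-hard to decide whether a knot with trivial Alexander polynomial is smoothly slice?
\end{question}

\begin{thebibliography}{99}

\bibitem{AHT} I. Agol, J. Hass and W. Thurston, \emph{The computational complexity of knot genus and spanning area}, Trans. Amer. Math. Soc. \textbf{358} (2006), 3821--3850.

\bibitem{BFKP} C. Balm, S. Friedl, E. Kalfagianni and M. Powell, \emph{Cosmetic crossings and Seifert matrices}, Comm. Anal. Geom. \textbf{20} (2012), 235--253.

\bibitem{CG} A. Casson and C. Gordon, \emph{Cobordism of classical knots}, in: \`A la recherche de la topologie perdue, Progr. Math. \textbf{62}, Birkh\"auser, 1986, 181--199.

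\bibitem{Cha08} J. C. Cha, \emph{Topological minimal genus and $L^2$-signatures}, Algebr. Geom. Topol. \textbf{8} (2008), 885--909.

\bibitem{Cha16} J. C. Cha, \emph{A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. \textbf{69} (2016), 1154--1209.

\bibitem{CMP} J. C. Cha, A. N. Miller and M. Powell, \emph{Two-solvable and two-bipolar knots with large four-genera}, Math. Res. Lett. \textbf{28} (2021), 331--382.

\bibitem{CHL} T. Cochran, S. Harvey and C. Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. \textbf{13} (2009), 1419--1482.

\bibitem{COT} T. Cochran, K. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. \textbf{157} (2003), 433--519.

\bibitem{DGKR} I. Dinur, V. Guruswami, S. Khot and O. Regev, \emph{A new multilayered PCP and the hardness of hypergraph vertex cover}, SIAM J. Comput. \textbf{34} (2005), 1129--1146.

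\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{FP} S. Friedl and M. Powell, \emph{A calculation of Blanchfield pairings of 3-manifolds and knots}, Mosc. Math. J. \textbf{17} (2017), 59--77.

\bibitem{Gilmer} P. Gilmer, \emph{On the slice genus of knots}, Invent. Math. \textbf{66} (1982), 191--197.

\bibitem{GL} P. Gilmer and C. Livingston, \emph{On embedding 3-manifolds in 4-space}, Topology \textbf{22} (1983), 241--252.

\bibitem{KT} D. Koenig and A. Tsvietkova, \emph{NP-hard problems naturally arising in knot theory}, Trans. Amer. Math. Soc. Ser. B \textbf{8} (2021), 420--441.

\bibitem{Lackenby} M. Lackenby, \emph{The efficient certification of knottedness and Thurston norm}, Adv. Math. \textbf{387} (2021), 107796.

\bibitem{Levine} J. Levine, \emph{A characterization of knot polynomials}, Topology \textbf{4} (1965), 135--141.

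\bibitem{Lovasz} L. Lov\'asz, \emph{Coverings and colorings of hypergraphs}, in: Proc. Fourth Southeastern Conference on Combinatorics, Graph Theory and Computing, 1973, 3--12.

\bibitem{MTW} J. Matou\v{s}ek, M. Tancer and U. Wagner, \emph{Hardness of embedding simplicial complexes in $\mathbb{R}^d$}, J. Eur. Math. Soc. \textbf{13} (2011), 259--295.

\bibitem{MRST} A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer, \emph{The unbearable hardness of unknotting}, Adv. Math. \textbf{381} (2021), 107648.

\end{thebibliography}

\end{document}
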